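\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\An}{\mathbb A}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Alfv\'en Wave Kinetic Equation]{Finite-Time Blow-up and Anomalous Dissipation for the Alfv\'en Wave Kinetic Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-wave kinetic equation of weak magnetohydrodynamic turbulence, with its exact collision kernel and without any isotropy assumption. Galtier, Nazarenko, Newell and Pouquet, who derived the equation, predicted that it carries energy to infinite wave number in finite time. We prove this for all data of finite energy and enstrophy for which both families of Alfv\'en waves are present at zero parallel wave number, a condition that is also necessary. First, the equation is locally well posed in this class, and the enstrophy of the inviscid solution blows up in finite time. Second, if a viscosity $\nu$ is added, the energy dissipated by a fixed time stays bounded below as $\nu\to0$. At zero parallel wave number, the smaller of the two Els\"asser energies tends to zero as $t\to\infty$, uniformly in $\nu$. The starting point is the dissipative linearization introduced by Pan and Wu for gravity water waves. Our main estimate is a lower bound for the dissipation across each level set of the spectrum, valid whatever the shape of that set.
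\end{abstract}

\maketitle

\section{Introduction}

In a conducting fluid threaded by a strong uniform magnetic field, small fluctuations travel along the field as Alfv\'en waves. Only waves travelling in opposite directions interact. The weak turbulence of these waves is a basic model for the solar corona and the solar wind. Its kinetic equation was derived by Galtier, Nazarenko, Newell and Pouquet \cite{GNNP00,GNNP02}; see also \cite[Chapter 14]{Naz}. The Kolmogorov--Zakharov spectrum $k_\perp^{-2}$ of this equation has finite energy at high wave numbers. The cascade is therefore expected to reach infinite wave number in finite time, and then to dissipate energy at a rate that does not vanish with the viscosity. For axisymmetric spectra, the accelerating front was observed numerically in \cite{GNNP00}, and its self-similar profile was computed in \cite{BGMN}. We are not aware of a proof of this prediction, or of a Cauchy theory for the equation.

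The mathematical theory of wave kinetic equations has developed quickly. The equation of the cubic Schr\"odinger model was derived by Deng and Hani \cite{DH}. Germain, Ionescu and Tran \cite{GIT} proved its local well-posedness by a fixed point argument. Ampatzoglou and L\'eger \cite{AL} and Zhu \cite{Zhu} determined how fast the kernel may grow before this approach fails. Pan and Wu \cite{PW} constructed local solutions for gravity water waves, whose kernel grows quadratically, by isolating a dissipative part of the collision operator. Their idea was applied to capillary waves by Wang \cite{Wang}, and was developed into a Sobolev well-posedness theory by Deng, Ionescu and Pusateri \cite{DIP}. All these well-posedness results are local in time.

Singularity formation has been proved mainly for isotropic spectra. Escobedo and Vel\'azquez \cite{EV} established blow-up and condensation for the Schr\"odinger model, and Luo and Liu \cite{LL} found the condensation threshold for its quasilinear version. The results closest to ours are those of Soffer and Tran \cite{SoT} and of Staffilani and Tran \cite{StT}. They prove that energy is lost to infinite frequency in finite time for isotropic three-wave and mixed three- and four-wave equations. These arguments use the reduction to one radial variable and the signs that radial test functions then produce.

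In this paper we prove blow-up and anomalous dissipation for Alfv\'en waves, with no assumption of isotropy or size on the data.

\subsection{Mathematical Setup and Main Result}
Write a wave vector as $(k,\zeta)\in\R^2\times\R$, where $\zeta$ is the component along the mean field. Let $e^\pm(t,k,\zeta)\ge0$ be the energy spectra of the two families of shear Alfv\'en waves. After the physical constants are absorbed into time, the equation of \cite{GNNP00,GNNP02} reads
\begin{equation}\label{WKE}\tag{WKE}
\partial_te^\pm(t,\cdot,\zeta)=\Qc_{e^\mp(t,\cdot,0)}\,e^\pm(t,\cdot,\zeta)-\nu|k|^2e^\pm(t,\cdot,\zeta),\qquad e^\pm|_{t=0}=e_0^\pm,
\end{equation}
where
\begin{equation}\label{eq:Q}
\Qc_gh(k)=\int_{\R^2}K(k,p)\,g(k-p)\,\big[h(p)-h(k)\big]\,dp,\qquad
K(k,p)=\frac{(k\cdot p)^2\,(k\times p)^2}{|k|^2\,|p|^2\,|k-p|^2}.
\end{equation}
Here $k\times p=k_1p_2-k_2p_1$. The parameter $\nu\geq0$ represents equal viscosity and resistivity acting across the field.

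The resonance condition forces one wave of each triad into the plane $\zeta=0$. Thus the functions $u=e^+(\cdot,\cdot,0)$ and $v=e^-(\cdot,\cdot,0)$ solve the closed system
\begin{equation}\label{eq:uv}
\partial_tu=\Qc_vu-\nu|k|^2u,\qquad\partial_tv=\Qc_uv-\nu|k|^2v,
\end{equation}
and every other slice solves a linear equation driven by $u$ or $v$.

All norms are taken in $k\in\R^2$, and $\hat k=k/|k|$. We write
\[
M_s(h)=\int|k|^s|h|\,dk,\qquad Y(h)=M_2(h),\qquad y(t)=Y(u(t))+Y(v(t)).
\]
We call $\|h\|_1$ the energy and $Y(h)$ the enstrophy of $h$, and let $L^1_2$ be the space where both are finite. The admissible class $\Bc$ consists of the pairs $e_0^\pm\geq0$ such that:
\begin{itemize}
\item $e_0^\pm(\cdot,\zeta)\in L^1_2$ for every $\zeta$;
\item $\zeta\mapsto e_0^\pm(\cdot,\zeta)$ is continuous with values in $L^1$;
\item $e^\pm_0(-k,-\zeta)=e^\pm_0(k,\zeta)$, as holds for the spectrum of any real field.
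\end{itemize}
In particular $u_0$ and $v_0$ are even. Throughout, $m=\max\{1,\|u_0\|_1,\|v_0\|_1\}$.

\begin{df}[Strong solutions]
A strong solution on $[0,T)$ is a pair $e^\pm\ge0$, with $u$ and $v$ even in $k$, such that for every $\zeta$ the slices $e^\pm(\cdot,\cdot,\zeta)$ belong to $C([0,T);L^1)\cap L^\infty_{\rm loc}([0,T);L^1_2)$ and satisfy the time-integrated form of \eqref{WKE} in $L^1$.
\end{df}

\begin{thm}\label{thm:LWP}
Let $e_0^\pm\in\Bc$ and $\nu\ge0$. Then \eqref{WKE} has a unique maximal strong solution $e^\pm_\nu$. For $\nu>0$ it is global. For $\nu=0$ its lifespan $T_*$ satisfies $T_*-t\geq1/y(t)$ for all $t<T_*$. Every slice $h$ obeys the energy identity
\begin{equation}\label{eq:energy}
\|h(t)\|_1+\nu\int_0^tY(h(\tau))\,d\tau=\|h(0)\|_1 .
\end{equation}
Moreover, for each $T<T_*$ there is $C_T$ such that, for all $\nu>0$ and $\zeta\in\R$,
\begin{equation}\label{eq:inviscid}
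\sup_{0\le t\le T}\big\|e^\pm_\nu(t,\cdot,\zeta)-e^\pm_{\nu=0}(t,\cdot,\zeta)\big\|_1\le C_T\,\nu\,Y\big(e_0^\pm(\cdot,\zeta)\big).
\end{equation}
\end{thm}

Thus the energy that a slice dissipates up to a time $T<T_*$ is $O(\nu)$. Our main theorem shows that this regime always ends.

\begin{thm}\label{thm:main}
Let $e_0^\pm\in\Bc$, and assume that neither $u_0$ nor $v_0$ vanishes identically.
\begin{enumerate}[(i)]
\item \textup{(Blow-up.)} We have $T_*<\infty$. Every slice $h$ of the inviscid solution with $h(0)\neq0$ satisfies $Y(h(t))\to\infty$ as $t\uparrow T_*$.
\item \textup{(Decay uniform in the viscosity.)} We have
\[
\lim_{t\to\infty}\ \sup_{0<\nu\le1}\ \min\big\{\|u_\nu(t)\|_1,\ \|v_\nu(t)\|_1\big\}=0 .
\]
\item \textup{(Anomalous dissipation.)} There is $T<\infty$ such that
\[
\inf_{0<\nu\le1}\ \nu\int_0^T\!\!\int_{\R}\int_{\R^2}|k|^2\big(e_\nu^++e_\nu^-\big)\,dk\,d\zeta\,dt>0 .
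\]
\end{enumerate}
\end{thm}

Both theorems are proved in Section~\ref{sec:proof}.

\begin{remark}
The hypothesis is necessary. If $v_0=0$, then $v\equiv0$ and $u=e^{-\nu t|k|^2}u_0$, so $y$ is bounded and $T_*=\infty$. In the balanced case $u_0=v_0$, part (ii) says that all the energy in the plane $\zeta=0$ is dissipated, on a time scale independent of $\nu$. In general, it says that at most one family survives in that plane. This is the kinetic counterpart of the relaxation scenario of Dobrowolny, Mangeney and Veltri \cite{DMV}.
\end{remark}

\begin{remark}
We do not prove that the loss of energy starts exactly at $T_*$, and we do not identify the spectral exponents seen in \cite{GNNP00,BGMN}. We also take \eqref{WKE} as given. Its derivation from the magnetohydrodynamic equations, which presupposes regularity of the spectra across $\zeta=0$, is a separate problem.
\end{remark}

\subsection{Comparison with the gravity wave kinetic model and our approach}
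The loss rate in \eqref{eq:Q} grows like $|k|^2$, as it does for gravity waves. Pan and Wu \cite{PW} overcome this growth with two observations. If the low-frequency factors are frozen, the unbounded part of the collision operator is a symmetric jump operator, hence dissipative on every $L^p$. If this operator is commuted with a weight, the first-order term cancels by symmetry, and the second-order term is bounded precisely when the growth is at most quadratic. Both observations apply to $\Qc_g$, and they give Theorem~\ref{thm:LWP}.

In \cite{PW} only the sign of the dissipation is used. We obtain Theorem~\ref{thm:main} by bounding the dissipation from below. The total dissipation available at each level of the spectrum is finite, so a strong enough lower bound forces the energy to disappear.

The obstacle is anisotropy. The kernel vanishes on collinear triads, so spectra concentrated on one line through the origin are formally stationary. We must exclude that a solution slows down its own cascade by approaching such a state. For axisymmetric data this difficulty is absent, and Lemma~\ref{lem:weights} below gives $\frac{d}{dt}Y(u)\geq\frac18Y(u)Y(v)$ when $\nu=0$, and likewise for $v$. That inequality yields blow-up, but not loss of energy.

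Several classical ideas enter the proof. The summation over dyadic levels is modelled on the gelation argument of Escobedo, Mischler and Perthame \cite{EMP}, with levels of the spectrum in place of cluster sizes. Lemma~\ref{lem:nash} follows the Fourier argument of Nash \cite{Nash}, combined with a sumset device going back to Hal\'asz \cite{Hal}. The lower bound near the origin comes from iterating the gain term, as for the Boltzmann equation \cite{PuW}. Nash-type inequalities were used by Rowan \cite{Row} to prove anomalous diffusion in the Kraichnan model. There the advecting field is prescribed and rough from the start, whereas here the small scales must be created by the solution.

\subsection{Outline of the proof}
For $g\geq0$, the dissipation is measured by the Dirichlet form
\begin{equation}\label{eq:D}
\Dc_g(\psi)=\iint K(k,k+q)\,g(q)\,\big[\psi(k+q)-\psi(k)\big]^2\,dk\,dq .
\end{equation}

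\medskip
\noindent\textbf{The budget at each level.} Let $\psi$ be a Lipschitz function of $u$ which equals $1$ where $u\ge\delta$ and $0$ where $u\le\delta/2$. Dissipativity gives $\int_0^\infty\Dc_v(\psi)\,dt\le4m/\delta$, for every $\nu$.

\medskip
\noindent\textbf{The reservoir near the origin.} Long waves are removed slowly. We show that at time $t$ both spectra are at least $c\eps^2$ on an annulus of radius $\eps\sim t^{-1/2}$. This supplies a small amount of scattering in every direction, however anisotropic the rest of the solution may be.

\medskip
\noindent\textbf{The coercivity estimate.} The heuristic picture is as follows. Suppose that a fixed amount of the energy of $u$ sits at level $\delta$, on a set of area about $1/\delta$, and that $v$ is at least as spread out. If this set mostly keeps a distance $w$ from the zeros of the kernel, the bulk of $v$ scatters it at rate $w^2$. Otherwise much of it lies in a tube of width $w$, and so extends to wave numbers of size $1/(\delta w)$. There the reservoir pushes it out of the tube at rate $\eps^6\delta^{-2}w^{-4}$. The two rates agree when $w=\eps\delta^{-1/3}$, so the rate is always at least $\eps^2\delta^{-2/3}$. Proposition~\ref{prop:coercive} makes this precise.

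\medskip
\noindent\textbf{The summation.} As long as both families keep a fixed amount of energy, this estimate applies to one of them at some dyadic level. The numbers $\delta^{2/3}$ are summable over the dyadic levels, so the budgets bound $\int\eps(t)^2dt$. Since $\int^\infty dt/t=\infty$, this can last only for a bounded time.

\section{Structure of the Collision Kernel for Alfv\'en Waves}

For $n\in(0,\infty]$ let $K_n=\min\{K,n\}$, and let $\Qc^n_g$ be the operator \eqref{eq:Q} with kernel $K_n$. For $q\ne0$ define
\[
\Gamma_q=\R q\ \cup\ \{k:\ k\cdot(k+q)=0\}.
\]
This is the union of a line and of the circle with centre $-q/2$ and radius $|q|/2$. We ignore the null sets on which a denominator vanishes.

\begin{prop}\label{prop:kernel}
Put $K_\pm=K(k,k\pm q)$. Then:
\begin{enumerate}[(a)]
\item $0\le K(k,p)=K(p,k)\le\min\{|k|^2,|p|^2\}$;
\item $|K_n(k,k+q)-K_n(k,k-q)|\le|k||q|$ for every $n$;
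\item $\frac12(K_++K_-)|q|^2+(K_+-K_-)\,k\cdot q\ge(k\times q)^2(\hat k\cdot\hat q)^2$;
\item $K_+\ge\frac18\operatorname{dist}(k,\Gamma_q)^2$;
\item $K_+\geq\frac34(k\times\hat q)^2$ whenever $|k\times\hat q|\ge2|q|$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $k\times(k\pm q)=\pm k\times q$, we have
\begin{equation}\label{eq:Kpm}
K_\pm=(k\times\hat q)^2\Big(1-\frac{(k\times q)^2}{|k|^2|k\pm q|^2}\Big),
\end{equation}
where the last factor is the squared cosine of the angle between $k$ and $k\pm q$. Together with the symmetry of $K$, this gives (a). It also gives (e), because $|k+q|\ge|k\times\hat q|$.

Let $\theta$ be the angle between $k$ and $q$. Set $\Sigma=|k|^2+|q|^2$ and
\[
\Delta=|k+q|^2|k-q|^2=\Sigma^2-4(k\cdot q)^2=(|k|^2-|q|^2)^2+4(k\times q)^2 .
\]
Then $b=4(k\times q)^2/\Delta$ lies in $[0,1]$, and \eqref{eq:Kpm} yields
\[
K_+-K_-=(k\times\hat q)^2\,b\,\frac{k\cdot q}{|k|^2},\qquad
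\frac{K_++K_-}{2}=(k\times\hat q)^2\Big(1-\frac{b\Sigma}{4|k|^2}\Big).
\]
The first identity proves (b), since $\min\{\cdot,n\}$ is $1$-Lipschitz. The left side of (c) equals $(k\times q)^2\big(1-b\Sigma/(4|k|^2)+b\cos^2\theta\big)$, and (c) follows from
\[
\frac{b\Sigma}{4|k|^2}\le\frac{b\Sigma^2}{4|k|^2|q|^2}=\sin^2\theta+b\cos^2\theta .
\]

For (d), let $p=k+q$ and $r=\min\{|k|,|p|\}$, and let $\phi$ be the angle between $k$ and $p$. Let $d_1=|k\times\hat q|$ and $d_2=\big||k+q/2|-|q|/2\big|$ be the distances from $k$ to the line and to the circle. Then $K_+=d_1^2\cos^2\phi$. We have
\[
|k\cdot p|=d_2\big(|k+q/2|+|q|/2\big)\ge d_2\max\{|k|,|p|\},\qquad
|k\times p|=d_1|q|\le2d_1\max\{|k|,|p|\},
\]
so $|\cos\phi|\ge d_2/r$ and $|\sin\phi|\le2d_1/r$. If $\cos^2\phi\ge\frac12$, then $K_+\ge d_1^2/2$. Otherwise $d_1^2\ge r^2/8$, and then $K_+\ge d_2^2/8$.
\end{proof}

\begin{lem}\label{lem:thin}
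There is an absolute constant $C_0$ such that, for all $q\neq0$ and $w>0$, every translate $N$ of the set $\{k:\operatorname{dist}(k,\Gamma_q)<w\}$ satisfies
\begin{equation}\label{eq:thin}
|N\cap B(p,r)|\le C_0\,wr\qquad\text{for all }p\in\R^2,\ r>0 .
\end{equation}
\end{lem}

\begin{proof}
This is clear for $r\le w$. For $r>w$, the part of the line or of the circle inside $B(p,2r)$ is a single arc of length at most $4\pi r$. Its $w$-neighbourhood has area $O(wr)$.
\end{proof}

\section{Dissipativity and Operator Bounds}\label{sec:diss}

By Proposition~\ref{prop:kernel}(a), for any $g\in L^1$ and $h\in L^1_2$ the gain and loss terms of $\Qc_g^nh$ are separately integrable, and
\begin{equation}\label{eq:L1bound}
\|\Qc^n_gh\|_1\le2\|g\|_1Y(h).
\end{equation}
When $g$ is even, $K_n(k,p)g(k-p)$ is symmetric in $(k,p)$, and in particular $\int\Qc_g^nh\,dk=0$. The next two lemmas are the analogues of the dissipativity and commutator estimates of \cite{PW}.

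\begin{lem}\label{lem:diss}
Let $g\in L^\infty([0,T];L^1)$ be nonnegative and even, and let $F\in L^1([0,T];L^1)$. Let $h\in C([0,T];L^1)\cap L^\infty([0,T];L^1_2)$ be a real solution of
\begin{equation}\label{eq:lin}
\partial_th=\Qc^n_gh-\nu|k|^2h+F .
\end{equation}
Then
\begin{equation}\label{eq:contr}
\|h(t)\|_1\le\|h(0)\|_1+\int_0^t\|F\|_1\,d\tau .
\end{equation}
Suppose in addition that $h\ge0$, $F=0$ and $n=\infty$, and let $\delta>0$. Then $\int(h-\delta)_+dk$ is nonincreasing in time, and
\begin{equation}\label{eq:budget}
\int_0^T\Dc_g\big(\chi_\delta(h)\big)\,dt\le\frac{4\|h(0)\|_1}{\delta},\qquad\text{where }\chi_\delta(s)=\min\big\{1,(2s/\delta-1)_+\big\}.
\end{equation}
\end{lem}

\begin{proof}
Let $\chi:\R\to[-1,1]$ be nondecreasing with $\chi(0)=0$, and let $\Phi(s)=\int_0^s\chi$. For almost every $k$ the function $t\mapsto h(t,k)$ is absolutely continuous, so $\partial_t\Phi(h)=\chi(h)\partial_th$ almost everywhere. We integrate in $k$, use $h\chi(h)\ge0$ to drop the viscous term, and symmetrize in $(k,p)$. This gives
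\[
\frac{d}{dt}\int\Phi(h)\,dk+\frac12\iint K_n\,g(k-p)\big[h(k)-h(p)\big]\big[\chi(h(k))-\chi(h(p))\big]\,dk\,dp\le\|F\|_1 .
\]
The double integral is nonnegative. The three claims follow by taking $\chi=\operatorname{sign}$, $\chi=\mathbf 1_{(\delta,\infty)}$ and $\chi=\chi_\delta$. In the last case we use $0\le\Phi(h)\le h$ and
$(s-s')(\chi_\delta(s)-\chi_\delta(s'))\ge\frac\delta2(\chi_\delta(s)-\chi_\delta(s'))^2$.
\end{proof}

\begin{lem}\label{lem:weights}
Let $g,h\ge0$, with $g$ even.
\begin{enumerate}[(a)]
\item If $n<\infty$, $s\ge2$, and $g,h$ have all moments finite, then
\[
\int|k|^s\,\Qc^n_gh\,dk\le C_s\big(M_s(h)Y(g)+Y(h)M_s(g)\big),\qquad\text{with }C_2=1 .
\]
\item Let $h$ be as in Lemma~\ref{lem:diss} with $n=\infty$ and $F=0$, and let $g\in L^\infty([0,T];L^1_2)$. Then
\begin{equation}\label{eq:Yup}
Y(h(t))\le Y(h(0))\exp\Big(2\int_0^tY(g)\,d\tau\Big).
\end{equation}
If $\nu=0$, then also
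\begin{equation}\label{eq:Ylow}
Y(h(t))\ge Y(h(0))+\int_0^t\!\!\iint h(k)g(q)\,(k\times q)^2(\hat k\cdot\hat q)^2\,dk\,dq\,d\tau .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By the symmetry of the kernel and the evenness of $g$,
\[
\int\varphi\,\Qc_g^nh\,dk=\iint h(k)g(q)\,\Ac\varphi\,dk\,dq,\qquad
\Ac\varphi=\frac12\sum_\pm K_n(k,k\pm q)\big[\varphi(k\pm q)-\varphi(k)\big].
\]
Expand $\varphi$ to second order. The two first-order terms have opposite signs, so Proposition~\ref{prop:kernel}(a),(b) gives
\begin{equation}\label{eq:A}
|\Ac\varphi|\le\tfrac12|k||q|^2\,|\nabla\varphi(k)|+\tfrac12|k|^2|q|^2\sup_{B(k,|q|)}|\nabla^2\varphi| .
\end{equation}
For $\varphi=|k|^s$ the right side is at most $C_s(|k|^s|q|^2+|k|^2|q|^s)$, and for $s=2$ it equals $2|k|^2|q|^2$. This proves (a).

For (b), test the equation with $\varphi_R=|k|^2\rho(k/R)$, where $\rho\ge0$ is a smooth cutoff equal to $1$ near the origin. By \eqref{eq:A}, $|\Ac\varphi_R|\le C|k|^2|q|^2$ uniformly in $R$. The viscous term has a favourable sign, so dominated convergence yields
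\[
Y(h(t))\le Y(h(0))+\int_0^t\!\!\iint h(k)g(q)\,\Ac(|k|^2)\,dk\,dq\,d\tau,
\]
with equality if $\nu=0$. Now \eqref{eq:Yup} follows from Gr\"onwall's inequality. Since $\Ac(|k|^2)$ is the left side of Proposition~\ref{prop:kernel}(c), we also get \eqref{eq:Ylow}.
\end{proof}

We turn to lower bounds. Let $\An_\eps=\{q:\eps/2\le|q|\le\eps\}$.

\begin{lem}\label{lem:res}
Assume $u_0\ne0$ and $v_0\neq0$. There are $c_0,\eps_0>0$, depending only on $u_0$ and $v_0$, such that every global strong solution with $0\le\nu\le1$ satisfies, for $t\geq1$,
\[
u(t,\cdot)\geq c_0\,\eps(t)^2\quad\text{and}\quad v(t,\cdot)\ge c_0\,\eps(t)^2\quad\text{a.e. on }\An_{\eps(t)},\qquad\text{where }\eps(t)=\eps_0t^{-1/2}.
\]
\end{lem}

The next inequality contains no geometric assumption on $g$ or $\psi$.

\begin{lem}\label{lem:nash}
Let $0<\mu\le1$ and $\delta>0$. Suppose that $0\le g\le2\delta$ and $\|g\|_1=\mu$. Suppose that $\psi\in L^1\cap L^2$ satisfies $\|\psi\|_1\le2m/\delta$ and $\|\psi\|_2^2\ge\mu/\delta$. Then
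\[
\iint g(q)\big[\psi(k+q)-\psi(k)\big]^2dk\,dq\ge\frac{\mu^3}{162\,m^2}\,\|\psi\|_2^2 .
\]
\end{lem}

Lemmas~\ref{lem:res} and~\ref{lem:nash} are proved in Appendix~\ref{app}. To insert the kernel into Lemma~\ref{lem:nash}, we must control $\psi$ near the zeros of $K$. The reservoir does this.

\begin{lem}\label{lem:tube}
Let $v\ge0$, with $v\geq c_0\eps^2$ on $\An_\eps$. Let $\psi\in L^2$ with $0\le\psi\le1$, and let $N$ satisfy \eqref{eq:thin}. Then for every $L\ge4\eps$ and every integer $\ell\ge1$,
\[
\int_N\psi^2\,dk\le C\Big(Lw+\frac{w}{\ell\eps}\|\psi\|_2^2+\frac{\ell^2}{\eps^4L^2}\,\Dc_v(\psi)\Big),
\]
where $C$ depends only on $c_0$.
\end{lem}

\begin{proof}
The contribution of $N\cap B(0,L)$ is at most $C_0Lw$. Let
\[
G=\{(k,q):\ q\in\An_\eps,\ |k\times\hat q|\ge L/2\}.
\]
If $|k|\ge L$, then $(k,q)\in G$ for a set of $q$ that fills at least half of $\An_\eps$. Average the inequality $\psi(k)^2\le2\psi(k+\ell q)^2+2[\psi(k+\ell q)-\psi(k)]^2$ over these $q$, and integrate in $k$. We obtain
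\[
\int_{N\setminus B(0,L)}\psi^2\le\frac{4}{|\An_\eps|}\Big(\int_N\int_{\An_\eps}\psi(k+\ell q)^2\,dq\,dk+\iint_G\big[\psi(k+\ell q)-\psi(k)\big]^2dk\,dq\Big).
\]
By \eqref{eq:thin}, the first integral on the right is at most
\[
\int\psi(p)^2\,\ell^{-2}\,|N\cap B(p,\ell\eps)|\,dp\le\frac{C_0w\eps}{\ell}\|\psi\|_2^2 .
\]
The set $G$ is invariant under $(k,q)\mapsto(k+q,q)$. By telescoping and the Cauchy--Schwarz inequality, the second integral is therefore at most $\ell^2\iint_G[\psi(k+q)-\psi(k)]^2$. On $G$ we have $|k\times\hat q|\ge2|q|$, so Proposition~\ref{prop:kernel}(e) gives $K(k,k+q)v(q)\ge\frac{3}{16}c_0\eps^2L^2$. Since $|\An_\eps|=\frac34\pi\eps^2$, the lemma follows.
\end{proof}

We can now prove the main estimate.

\begin{prop}\label{prop:coercive}
Given $m\ge1$ and $c_0,a_*>0$, there is $c>0$ with the following property. Let $0<\mu\le1$ and $\delta>0$, and assume that $a:=\mu/\delta\ge a_*$. Let $u,v\ge0$ satisfy
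\[
\|u\|_1\le m,\qquad\delta\,|\{u>\delta\}|\ge\mu,\qquad\int\min\{v,2\delta\}\,dq\ge\mu .
\]
Suppose that $v\ge c_0\eps^2$ on $\An_\eps$ for some $\eps>0$ with $\eps^2\le c\,\mu^2a^{2/3}$. Then
\[
\Dc_v\big(\chi_\delta(u)\big)\ge c\,\eps^2\mu^{10}a^{5/3}.
\]
\end{prop}

\begin{proof}
Constants may depend on $m$, $c_0$ and $a_*$. Put $\psi=\chi_\delta(u)$, $A=\|\psi\|_2^2$ and $\Dc=\Dc_v(\psi)$. Since $\mathbf 1_{\{u>\delta\}}\le\psi\le2u/\delta$, we have $A\ge a$ and $\|\psi\|_1\le2m/\delta$. Let $g$ be the constant multiple of $\min\{v,2\delta\}$ with $\|g\|_1=\mu$. Then $g\le\min\{v,2\delta\}$, and Lemma~\ref{lem:nash} applies.

Fix $w>0$ and let $N_q=\{k:\operatorname{dist}(k,\Gamma_q)<w\}$. We split the double integral in Lemma~\ref{lem:nash} according to whether $k\in N_q$. By Proposition~\ref{prop:kernel}(d), the part with $k\notin N_q$ is at most $8w^{-2}\Dc$. The remaining part is at most
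\[
2\int g(q)\Big(\int_{N_q}\psi^2+\int_{N_q+q}\psi^2\Big)\,dq .
\]
Lemmas~\ref{lem:thin} and~\ref{lem:tube} bound both inner integrals uniformly in $q$. Hence, for $L\ge4\eps$ and $\ell\geq1$,
\begin{equation}\label{eq:three}
\mu^3A\le C_1\Big(\frac{\Dc}{w^2}+\mu Lw+\frac{\mu w}{\ell\eps}A+\frac{\mu\ell^2}{\eps^4L^2}\,\Dc\Big).
\end{equation}
With $\kappa=1/(4C_1)$, choose
\[
w=\eps a^{1/3},\qquad L=\frac{\kappa\mu^2a^{2/3}}{\eps},\qquad\ell=\Big\lceil\frac{a^{1/3}}{\kappa\mu^2}\Big\rceil .
\]
The condition $L\ge4\eps$ holds if $c\le\kappa/4$. The second and third terms in the bracket of \eqref{eq:three} are each at most $\kappa\mu^3A$, so they can be absorbed on the left. Since $a\ge a_*$ and $\mu\le1$, we have $\ell\le Ca^{1/3}\mu^{-2}$. Therefore
\[
\mu^3a\le\mu^3A\le C\big(\eps^{-2}a^{-2/3}+\mu^{-7}\eps^{-2}a^{-2/3}\big)\,\Dc,
\]
which proves the claim.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

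\begin{proof}[Proof of Theorem~\ref{thm:LWP}]
We write $h$ for any slice of $e^\pm$, and $g$ for the function, $v$ or $u$, that drives it.

\medskip
\noindent\textbf{Step 1: Approximate solutions.} For an integer $n\geq1$, replace $K$ by $K_n$ and multiply the data by $\mathbf 1_{\{|k|\le n^{1/4}\}}$. For $s\geq0$ we have
\[
M_s(\Qc^n_gh)\le C_s'\,n\big(\|g\|_1M_s(h)+M_s(g)\|h\|_1\big).
\]
If $g\ge0$ is even and $\|g\|_1\le m$, then $\Qc^n_g+nm$ preserves nonnegativity, and the linear flow of $\Qc^n_g-\nu|k|^2$ is a contraction on $L^1$. Consider the scheme in which the coefficients of \eqref{eq:uv} are frozen at the previous iterate. It preserves nonnegativity, evenness and the bound $m$ on the energies. It converges in $L^1$ on a time interval depending only on $n$ and $m$. Repeating the argument, we obtain global nonnegative solutions $(u_n,v_n)$, and then all the slices $h_n$. All their moments are finite, by the displayed bound.

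Fix $T<1/y(0)$. Lemma~\ref{lem:weights}(a) gives $y_n'\le4Y(u_n)Y(v_n)\le y_n^2$, so $y_n$ is bounded on $[0,T]$, uniformly in $n$. We apply the same lemma with $s=2$ and $s=4$, first at $\zeta=0$ and then on any slice. The initial fourth moments are $O(\sqrt n)$, so on $[0,T]$
\[
Y(h_n)\le C,\qquad M_4(h_n)\le C\sqrt n ,
\]
where $C$ may depend on the slice but not on $n$.

\medskip
\noindent\textbf{Step 2: Convergence.} Let $n'\ge n$. The difference $h_{n'}-h_n$ solves \eqref{eq:lin} with the operator $\Qc^{n'}_{g_{n'}}$ and the source
\[
F=\Qc^{n'}_{g_{n'}-g_n}h_n+\big(\Qc^{n'}_{g_n}-\Qc^n_{g_n}\big)h_n .
\]
Since $0\le K_{n'}-K_n\le K^2/n\le\min\{|k|,|p|\}^4/n$, we have
\[
\|F\|_1\le2Y(h_n)\|g_{n'}-g_n\|_1+\frac{2m}{n}M_4(h_n)\le C\|g_{n'}-g_n\|_1+Cn^{-1/2}.
\]
By \eqref{eq:contr} and Gr\"onwall's inequality, $(u_n,v_n)$ is a Cauchy sequence in $C([0,T];L^1)$. By \eqref{eq:contr} again, so is every $h_n$. The limits are bounded in $L^1_2$ by Fatou's lemma.

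For $|k|\le R$ the kernel is at most $R^2$, so the equation passes to the limit in $L^1(B(0,R))$ for every $R$. By \eqref{eq:L1bound} it holds in $L^1$. Integrating it in $k$ gives \eqref{eq:energy}.

\medskip
\noindent\textbf{Step 3: Uniqueness and the inviscid limit.} Take two strong solutions with the same data and viscosities $\nu,\tilde\nu$. The difference $h-\tilde h$ solves \eqref{eq:lin} with $F=\Qc_{g-\tilde g}\tilde h-(\nu-\tilde\nu)|k|^2\tilde h$. Hence
\[
\|h(t)-\tilde h(t)\|_1\le\int_0^t\big(2\|g-\tilde g\|_1+|\nu-\tilde\nu|\big)\,Y(\tilde h)\,d\tau .
\]
We use this first at $\zeta=0$, with Gr\"onwall's inequality, and then for general $\zeta$. For $\nu=\tilde\nu$ it gives uniqueness. For $\tilde\nu=0$, together with \eqref{eq:Yup}, it gives \eqref{eq:inviscid}.

The reality symmetry is preserved, by uniqueness. Two slices of the same family solve the same linear equation, so \eqref{eq:contr} also gives
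\begin{equation}\label{eq:zeta}
\|e^\pm_\nu(t,\cdot,\zeta)-e^\pm_\nu(t,\cdot,\zeta')\|_1\le\|e_0^\pm(\cdot,\zeta)-e_0^\pm(\cdot,\zeta')\|_1 .
\end{equation}
Thus the solution stays in $\Bc$.

\medskip
\noindent\textbf{Step 4: Lifespan.} Restarting at time $t$ extends the solution to $[t,t+1/y(t))$. In particular, the lifespan can be finite only if $y$ is unbounded. If $\nu>0$, then \eqref{eq:energy} gives $\int_0^ty\,d\tau\le2m/\nu$. By \eqref{eq:Yup}, $y$ is bounded, so the solution is global.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All three parts follow from one statement.

\medskip
\noindent\textbf{Claim.} \emph{For every $\eta\in(0,1]$ there is $T_\eta<\infty$, depending only on $\eta$, $u_0$ and $v_0$, such that every global strong solution with $0\le\nu\le1$ satisfies}
\[
\min\{\|u(T)\|_1,\|v(T)\|_1\}<\eta\qquad\text{for all }T\geq T_\eta .
\]

\medskip
\noindent\textbf{Step 1: Choice of a level.} Suppose that $\|u(T)\|_1\geq\eta$ and $\|v(T)\|_1\ge\eta$. By \eqref{eq:energy}, the same bounds hold on $[0,T]$. Choose $\delta_0$ so large that $\int(u_0-\delta_0)_+$ and $\int(v_0-\delta_0)_+$ are at most $\eta/2$. By Lemma~\ref{lem:diss}, for $t\le T$,
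\begin{equation}\label{eq:bulk}
\int\min\{u(t),\delta_0\}\,dk\ge\frac\eta2,\qquad\int\min\{v(t),\delta_0\}\,dk\ge\frac\eta2 .
\end{equation}
For $j\ge1$ put
\[
\delta_j=2^{-j}\delta_0,\qquad\mu_j=\frac{\eta}{200}\,2^{-j/20},\qquad a_j=\frac{\mu_j}{\delta_j}.
\]
Then $\sum_{j\ge1}\mu_j\le\eta/4$. For any nonnegative $h\in L^1$, the layer cake formula gives
\begin{equation}\label{eq:layer}
\int\min\{h,\delta_{j-1}\}\,dk-\int\min\{h,\delta_j\}\,dk\le\delta_j\,|\{h>\delta_j\}|,
\end{equation}
and $\int\min\{h,\delta_j\}\,dk\to0$ as $j\to\infty$.

Fix $t\le T$. By \eqref{eq:bulk} and \eqref{eq:layer}, there is some $j\ge1$ with
\[
\delta_j|\{u(t)>\delta_j\}|\ge\mu_j\qquad\text{or}\qquad\delta_j|\{v(t)>\delta_j\}|\ge\mu_j .
\]
Take the least such $j$, and suppose for instance that the first inequality holds. By minimality, \eqref{eq:bulk} and \eqref{eq:layer} give
\[
\int\min\{v(t),2\delta_j\}\,dk\ge\frac\eta2-\sum_{1\le i<j}\mu_i\ge\frac\eta4\ge\mu_j .
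\]

\medskip
\noindent\textbf{Step 2: Summation.} Let $c_0$ and $\eps(t)$ be given by Lemma~\ref{lem:res}, and let $c$ be given by Proposition~\ref{prop:coercive} with $a_*=a_1$. Both $a_j$ and $\mu_j^2a_j^{2/3}$ increase with $j$. So there is $t_1\ge1$, independent of $\nu$, such that $\eps(t)^2\le c\mu_j^2a_j^{2/3}$ for all $t\geq t_1$ and all $j\geq1$.

For $t\in[t_1,T]$, Proposition~\ref{prop:coercive} applies at the level found in Step~1, to $(u,v)$ or to $(v,u)$. In either case
\[
c\,\eps(t)^2\le\sum_{j\ge1}\mu_j^{-10}a_j^{-5/3}\Big[\Dc_{v(t)}\big(\chi_{\delta_j}(u(t))\big)+\Dc_{u(t)}\big(\chi_{\delta_j}(v(t))\big)\Big].
\]
If $T\geq t_1$, we integrate over $[t_1,T]$ and use \eqref{eq:budget}, together with $\delta_j^{-1}=a_j/\mu_j$. This yields
\[
c\,\eps_0^2\log\frac{T}{t_1}\le8m\sum_{j\ge1}\mu_j^{-11}a_j^{-2/3}=C(\eta,\delta_0)\sum_{j\ge1}2^{-j/12}<\infty ,
\]
because $\frac{11}{20}-\frac23\cdot\frac{19}{20}=-\frac1{12}$. This bounds $T$ independently of $\nu$, and proves the Claim. Since the viscous solutions are global, part (ii) follows.

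\medskip
\noindent\textbf{Step 3: Anomalous dissipation.} Take $\eta=\frac14\min\{1,\|u_0\|_1,\|v_0\|_1\}$ and $T=T_\eta$. Choose $\zeta_0>0$ such that $\|e_0^\pm(\cdot,\zeta)-e_0^\pm(\cdot,0)\|_1\le\eta$ for $|\zeta|\le\zeta_0$.

For each $\nu\in(0,1]$, one of the two families has energy less than $\eta$ at time $T$ in the plane $\zeta=0$. By \eqref{eq:zeta}, each slice of that family with $|\zeta|\le\zeta_0$ has energy at most $2\eta$ at time $T$. It had energy at least $3\eta$ at time $0$. By \eqref{eq:energy}, the quantity in (iii) is at least $2\zeta_0\eta$.

\medskip
\noindent\textbf{Step 4: Blow-up.} The inviscid solution conserves both energies, so by the Claim it cannot be global. Thus $T_*<\infty$, and $y(t)\ge1/(T_*-t)$.

Suppose that $\int_0^{T_*}Y(u)\,dt$ were finite. Then \eqref{eq:Yup} would show that $Y(v)$ is bounded, and then that $Y(u)$ is bounded, which is impossible. The same holds with $u$ and $v$ exchanged. Hence
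\[
\int_0^{T_*}Y(u)\,dt=\int_0^{T_*}Y(v)\,dt=\infty .
\]
Let $h$ be a slice with $h(0)\ne0$, driven by $g\in\{u,v\}$. Its loss rate is at most $m|k|^2$, so $h(t)\ge h_*:=e^{-m|k|^2T_*}h(0)$. The function
\[
\omega\longmapsto\int h_*(k)\,(k\times\omega)^2(\hat k\cdot\omega)^2\,dk
\]
is continuous and positive on the unit circle. Let $\gamma>0$ be its minimum. By \eqref{eq:Ylow}, $Y(h(t))\ge\gamma\int_0^tY(g)\,d\tau$, and this tends to infinity as $t\uparrow T_*$. This proves (i).
\end{proof}

\appendix

\section{Auxiliary Estimates}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:res}]
By symmetry it suffices to treat $u$. Put $\Lambda=m+1$. The total loss rate in \eqref{eq:uv} is at most $\Lambda|k|^2$, so for almost every $k$
\begin{equation}\label{eq:mild}
u(t,k)\ge e^{-\Lambda|k|^2t}\Big(u_0(k)+\int_0^t\!\!\int K(k,p)\,v(\tau,k-p)\,u(\tau,p)\,dp\,d\tau\Big).
\end{equation}
The same inequality holds with $u$ and $v$ exchanged. Define
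\[
g=e^{-\Lambda|k|^2}\min\{v_0,1\},\qquad f_0=e^{-\Lambda|k|^2}\min\{u_0,1\},
\]
and, for $j\geq0$,
\[
f_{j+1}(k)=\min\Big\{1,\ e^{-\Lambda|k|^2}\int K(k,p)\,g(k-p)\,f_j(p)\,dp\Big\}.
\]
These functions do not depend on $\nu$. On $[0,1]$ we have $v(t)\ge g$, and by induction from \eqref{eq:mild}, $u(t)\ge t^jf_j/j!$.

We first show that some $f_j$ overlaps with $g$. For $k\ne0$ we have $K(k,\cdot)>0$ almost everywhere. By induction, $\{f_j>0\}$ therefore coincides with $\{g^{*j}*f_0>0\}$ up to a null set. The function $g$ is even and nonzero, so $g*g$ is continuous and $g*g(0)=\|g\|_2^2>0$. Hence $g*g>0$ on some ball $B(0,r)$, and $g^{*2i}>0$ on $B(0,ir)$. For $i$ large it follows that
\[
\iint g(k)\,g^{*2i}(k-p)\,f_0(p)\,dp\,dk>0 .
\]
Fix such an $i$ and put $f=f_{2i}$. Then $0\le f\le1$ and $\int fg\,dk>0$. For $t\ge1$, \eqref{eq:mild} gives
\[
u(t,k)\ge\frac{e^{-\Lambda|k|^2t}}{(2i+1)!}\,I(k),\qquad I(k)=\int K(k,p)\,g(k-p)\,f(p)\,dp .
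\]

Let $k\to0$ along any sequence for which $\hat k$ converges, say to $\omega$. The ratio $K(k,p)/|k|^2$ is bounded by $1$, and it tends to $(\omega\cdot\hat p)^2(\omega\times\hat p)^2$ for each $p\neq0$. Also $g(k-\cdot)\to g$ in $L^1$. Therefore
\[
\frac{I(k)}{|k|^2}\longrightarrow\int(\omega\cdot\hat p)^2(\omega\times\hat p)^2\,g(p)f(p)\,dp>0 .
\]
By compactness of the circle, there are $c,\eps_0>0$ such that $I(k)\ge c|k|^2$ for $0<|k|\le\eps_0$. On $\An_{\eps(t)}$ we have $|k|^2t\le\eps_0^2$ and $|k|^2\ge\eps(t)^2/4$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nash}]
Let $\hat\psi(\xi)=\int e^{-ik\cdot\xi}\psi(k)\,dk$, and define
\[
\sigma(\xi)=\frac1{2\mu}\int g(q)\,|1-e^{iq\cdot\xi}|^2\,dq=1-\frac{\operatorname{Re}\hat g(\xi)}{\mu}.
\]
For an integer $\ell\ge1$, let $Z_\ell=\{\xi:\sigma(\xi)\le1/(2\ell^2)\}$. This set is compact and contains the origin. On $Z_1$ we have $|\hat g|\ge\mu/2$, so Plancherel's theorem gives
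\[
|Z_1|\le\frac{4(2\pi)^2\|g\|_2^2}{\mu^2}\le\frac{8(2\pi)^2\delta}{\mu}.
\]
By the triangle inequality in $L^2(g\,dq)$, the function $\sqrt\sigma$ is subadditive. So the $\ell$-fold sum $Z_\ell+\dots+Z_\ell$ is contained in $Z_1$. The Brunn--Minkowski inequality states that $|X+X'|^{1/2}\ge|X|^{1/2}+|X'|^{1/2}$ for nonempty compact sets $X,X'\subset\R^2$; see \cite{Gar}. It yields $|Z_\ell|\le|Z_1|/\ell^2$.

Using $|\hat\psi|\le\|\psi\|_1$ on $Z_\ell$, we obtain
\begin{align*}
\iint g(q)\big[\psi(k+q)-\psi(k)\big]^2dk\,dq
&=\frac{2\mu}{(2\pi)^2}\int\sigma|\hat\psi|^2\,d\xi
\ge\frac{\mu}{\ell^2}\Big(\|\psi\|_2^2-\frac{8\delta}{\mu\ell^2}\|\psi\|_1^2\Big)\\
&\ge\frac{\mu}{\ell^2}\Big(1-\frac{32m^2}{\mu^2\ell^2}\Big)\|\psi\|_2^2 .
\end{align*}
In the last step we used $\|\psi\|_1^2\le4m^2/\delta^2$ and $1/\delta\le\|\psi\|_2^2/\mu$. The lemma follows on taking $\ell=\lceil8m/\mu\rceil\le9m/\mu$.
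\end{proof}

\end{document}
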